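# Adaptive Adversaries and the Recovery Threshold of Semirandom Planted Clique

Claude

*Autonomous unpublished manuscript*

## Abstract

In the semirandom planted clique problem, a $k$-clique is joined to the rest of an $n$-vertex graph by random edges, and an adversary chooses all remaining edges. Steinhardt (2017) showed that the clique cannot be recovered from one of its vertices when $k=o(\sqrt n)$, and the true threshold has been conjectured to be $\sqrt{n\log n}$. We prove this conjecture and find the constant. If $k=(C+o(1))\sqrt{n\log_2 n}$ with $C\ge1$, the optimal probability of recovery tends to $\frac12(1+\sqrt{1-C^{-2}})$, and polynomial-time algorithms come arbitrarily close to it. If $k=o(\sqrt{n\log n})$, it tends to zero. The obstruction is adaptivity: against an oblivious adversary, $k=O(\log^2n)$ is enough. For the Feige–Kilian model, where the adversary may also delete edges, we determine the limiting probability for every $C>0$.

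## 1 Introduction

Planted clique is a central problem of average-case complexity [Jer92, Kuc95]. A clique $S$ of size $k$ is added to a random graph $G(n,\frac12)$, and the task is to find it. Exhaustive search succeeds once $k$ is a large multiple of $\log n$, while known efficient algorithms need $k=\Omega(\sqrt n)$ [AKS98].

This paper concerns the *semirandom* version of the problem [FK01, CSV17], in which only the edges leaving $S$ are random. An adversary controls the rest of the graph and can fill it with about $n/k$ disjoint copies of the planted clique. One therefore asks for a list of $O(n/k)$ sets containing $S$, or for $S$ itself when one of its vertices is revealed.

Steinhardt [Ste17] proved that these goals are out of reach, regardless of computation, when $k=o(\sqrt n)$. A series of algorithms [CSV17, MMT20, BKS23, BBKS24] culminated in that of Guruswami and Wang [GW25], which works when $k$ is a large multiple of $\sqrt{n\log n}$. Steinhardt suggested that the lower bound should rise to this scale (see the introduction of [BBKS24]), and [GW25] describe it as the conjectured optimum. To our knowledge, the lower bound has not been improved since 2017.

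> *How large must a semirandom planted clique be before the graph identifies it?*

We answer this question, including the leading constant. Three aspects of the answer deserve emphasis.

**The logarithm is necessary.** Recovery with probability bounded above $\frac12$ becomes possible exactly at $k=\sqrt{n\log_2n}$. Our lower bound uses no edge deletions, and it holds when the size of the clique is known exactly.

**Adaptive noise can absorb a rival signal.** Our strategy has a parallel in the work of Chen, Li, Tian and Zhu [CLTZ26] on variable selection. They show that noise chosen after the measurement matrix can swallow a second sparse signal, so that two supports explain the same data. They find this noise by inverting a near-identity operator. Here the random cut plays the part of the measurement matrix. We add many rival cliques, and reserve a few *noise vertices* to cancel the traces that the cliques leave in one another's cuts. The law of these vertices is again found by inverting a near-identity map.

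**Obliviousness removes the obstruction.** As in [CLTZ26], the order of play decides the threshold. If the adversary moves before the cut is drawn, cliques of polylogarithmic size are identifiable.

### 1.1 Problem statements

In every model, $S$ is a uniformly random $k$-subset of $[n]$ and is a clique of $G$. The *cut* is drawn by joining each pair in $S\times([n]\setminus S)$ independently with probability $\frac12$. The adversary knows $S$ and may be randomized. The estimator knows $k$. Logarithms are to base $2$.

**Problem 1 (Recovery from a vertex).** Given $G$ and a uniformly random $v\in S$, output $S$.

**Problem 2 (List recovery).** Given $G$, output a short list of sets that contains $S$.

The models differ in what the adversary may see and do.

**Model 1 (Oblivious model).** The adversary chooses the graph on $[n]\setminus S$ before the cut is drawn.

**Model 2 (Adaptive model [CSV17]).** The adversary chooses the graph on $[n]\setminus S$ after seeing the cut.

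**Model 3 (Feige–Kilian model [FK01]).** The adversary of Model 2 may also delete edges of the cut.

The *optimal success probability* in Problem 1 is the largest probability that a single estimator achieves against every adversary.

### 1.2 Our results

**Oblivious clique recovery.** We begin with a simple baseline.

**Theorem 1** (informal, see Theorem 4). *Under Model 1, if $k\ge10\log^2n$, then Problem 1 can be solved with high probability, as can Problem 2 with a list of size $n/k$.*

**Adaptive clique recovery.** Our main result settles the conjecture.

**Theorem 2** (informal, see Theorems 5 and 6 and Corollaries 3 and 4). *Under Model 2, let $k=(C+o(1))\sqrt{n\log n}$ with $C\ge1$. The optimal success probability in Problem 1 tends to*
$$s(C)=\frac{1+\sqrt{1-C^{-2}}}{2}.$$
*The shortest list that solves Problem 2 with high probability has size $(1/s(C)+o(1))\,n/k$. Both guarantees can be met in polynomial time, up to any fixed loss in probability.*

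*If $k\to\infty$ and $k\le\sqrt{n\log n}$, the optimal success probability is at most $\frac12+o(1)$. If moreover $k=o(\sqrt{n\log n})$, it is $o(1)$.*

The lower bound is the main work. Above $\sqrt n$, rival cliques must meet $S$ in blocks of many vertices, and each rival gives its block about $k$ extra common neighbors. Adjusting the edge density cannot hide this. We first find a noise law that makes the cut of *one* clique look uniform (Section 4.2). We then find a single law that does so for *all* the cliques at once (Sections 4.3 and 4.4).

**Clique recovery with deletions.** For $\sigma\in(0,1]$, define
$$\varphi(\sigma):=\max_{t\in\{1,2,\dots\}}\ \big(2t\sigma-t(t+1)\sigma^2\big).\tag{1}$$
The maximum is attained at $t=\lfloor1/\sigma\rfloor$. The function $\varphi$ is continuous and strictly decreasing, with $\varphi(1/t)=1-1/t$. For $C>1/\sqrt2$, let $s(C)$ be the solution of $\varphi(s)=1/(2C^2)$, and for $C\le1/\sqrt2$ let $s(C):=0$. When $C\ge1$, this agrees with the formula in Theorem 2.

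**Theorem 3** (informal, see Theorems 5 and 7). *Under Model 3, if $k=(C+o(1))\sqrt{n\log n}$ for any $C>0$, the optimal success probability in Problem 1 tends to $s(C)$.*

Our results have two limits. Under Model 2 with $C<1$, we only place the success probability between $s(C)$ and $\min\{\frac12,20C^2\}$. Also, our lower bounds concern lists of size $O(n/k)$. They do not rule out longer polynomial lists, or finding *some* $k$-clique.

### 1.3 Related work

**Algorithms.** Semirandom graph models go back to Blum and Spencer [BS95] and are surveyed in [Fei19]. Semidefinite programs handle $k$ of order about $n^{2/3}$ [CSV17, MMT20]. Buhai, Kothari and Steurer [BKS23] reach $k\ge n^{1/2+\varepsilon}$ under Model 3. Under Model 2, Błasiok, Buhai, Kothari and Steurer [BBKS24] reach $O(\sqrt n\log^2n)$ through the restricted isometry property, and [GW25] reach $O(\sqrt{n\log n})$. Our upper bounds are a modest refinement of this work. They combine the pruning rule of [BKS23], the integer form of Johnson's bound [Joh62], the algorithm of [GW25], and the v ertex-guessing device of [AKS98].

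**Lower bounds.** The closest earlier result is [Ste17]. From it we take the plan of building many overlapping cliques, arranged as lines of a finite geometry, each of which could be the planted one. That proof bounds the KL divergence of perturbed Bernoulli distributions and needs $k=o(\sqrt n)$. As [BBKS24] note, it also treats $k$ only as a lower bound on the size of the clique.

**Probabilistic tools.** Our noise law for one clique uses the soft local times of Popov and Teixeira [PT15]. Merging these laws is an instance of the marginal problem, which in general has no solution when the sets overlap in cycles [Vor62]. Lemma 8 shows that it has an approximate solution near the uniform measure. Lemma 11 is a domination argument in the spirit of [LSS97].

## 2 Preliminaries

### 2.1 Notation

**General notation.** Asymptotics are as $n\to\infty$, and "with high probability" means with probability $1-o(1)$. Implied constants may depend on parameters that are declared fixed, and $\widetilde O$ hides powers of $\log n$. We write $a_+:=\max\{a,0\}$ and $a_-:=\max\{-a,0\}$.

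**Functions on the cube.** We give $\{0,1\}^U$ the uniform measure $\mu$. Densities and the norms $\|\cdot\|_r$ of functions are taken with respect to $\mu$. For $T\subseteq U$, the function $\mathbb E[f\mid x_T]$ averages $f$ over the coordinates outside $T$. The *column* of a vertex $z\notin T$ on $T$ is the indicator vector of its neighbors in $T$. We write $|\cdot|$ for the Euclidean norm of a vector and $\|\cdot\|_{\mathrm F}$ for the Frobenius norm.

### 2.2 Probabilistic preliminaries

**Moment inequalities.** We use the Burkholder–Rosenthal inequality.

**Lemma 1** (Theorem 21.1, [Bur73]). *For $r\ge2$ there is $K_r$ such that every martingale difference sequence $(d_j)$ satisfies*
$$\Big\|\sum_jd_j\Big\|_r\le K_r\Big(\Big\|\sum_j\mathbb E[d_j^2\mid\mathcal F_{j-1}]\Big\|_{r/2}^{1/2}+\Big(\sum_j\|d_j\|_r^r\Big)^{1/r}\Big).$$

**Corollary 1.** *Let $X_1,X_2,\dots$ be finitely many independent mean-zero variables with $|X_j|\le D$. Suppose that $\sum_j\mathbb EX_j^2\le\beta^2$ and $\sum_j\mathbb E|X_j|^r\le\beta^r$.*

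1. *If each $Z_j$ is a function of $X_1,\dots,X_{j-1}$, then $\|\sum_jZ_jX_j\|_r\le2K_r\beta\max_j\|Z_j\|_r$.*
2. *If $4K_r\beta\le1$, then $\|\prod_j(1+X_j)-1-\sum_jX_j\|_r\le8K_r^2\beta^2$.*
3. *For real coefficients $c_A$, we have $\|\sum_{|A|=a}c_A\prod_{j\in A}X_j\|_r\le(2K_rD)^a(\sum_Ac_A^2)^{1/2}$.*

*Proof.* Item 1 follows from Lemma 1, independence, and the triangle inequality in $L^{r/2}$.

For Item 2, let $P_j:=\prod_{i\le j}(1+X_i)$ and $b:=\max_j\|P_j-1\|_r$. Since $P_j-1=\sum_{i\le j}P_{i-1}X_i$, Item 1 gives $b\le2K_r\beta(1+b)$, so $b\le4K_r\beta$. The quantity to be bounded equals $\sum_j(P_{j-1}-1)X_j$, and we apply Item 1 again.

For Item 3, Lemma 1 implies $\|\sum_jd_j\|_r\le2K_r(\sum_j\|d_j\|_r^2)^{1/2}$. Group the monomials by their largest index and induct on $a$. ∎

**Soft local times.** The next lemma extracts samples with prescribed laws from a Poisson process.

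**Lemma 2** (Section 4, [PT15]). *Let $\mu$ be a probability measure on a finite set $\Omega$, and let $f_1,\dots,f_m$ be densities with respect to $\mu$. Take a Poisson process on $\Omega\times\mathbb R_+$ with intensity $\mu\otimes\mathrm{Leb}$. Put $h_0:=0$ and $h_z:=h_{z-1}+\xi_zf_z$, where $\xi_z>0$ is the least value for which the graph of $h_z$ meets a new point of the process. Let $x_z\in\Omega$ be the location of that point.*

*Then all the $x_z$ and $\xi_z$ are independent, $x_z$ has density $f_z$, and $\xi_z\sim\mathrm{Exp}(1)$. Given these variables, the remaining points form a Poisson process of the same intensity in the region above the graph of $h_m$.*

**Gaussian coupling.** A *Stein kernel* of a centered random vector $X$ is a matrix-valued function $\kappa$ with $\mathbb E[X\phi(X)]=\mathbb E[\kappa(X)\nabla\phi(X)]$ for all smooth test functions $\phi$.

**Lemma 3** (Proposition 3.1, [LNP15]). *If $X$ has Stein kernel $\kappa$, it can be coupled with a standard Gaussian vector $Z$ so that $\mathbb E|X-Z|^2\le\mathbb E\|\kappa(X)-I\|_{\mathrm F}^2$.*

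**Corollary 2.** *Let $X=\sum_z(\xi_z-1)v_z$, where the $v_z$ are fixed vectors and the $\xi_z$ are independent $\mathrm{Exp}(1)$ variables. There is a coupling with a standard Gaussian vector $Z$ such that*
$$\mathbb E|X-Z|^2\le\Big\|\sum_zv_zv_z^\top-I\Big\|_{\mathrm F}^2+\sum_z|v_z|^4.$$

*Proof.* Integration by parts gives $\mathbb E[(\xi-1)\phi(\xi)]=\mathbb E[\xi\phi'(\xi)]$. Hence $\mathbb E[\sum_z\xi_zv_zv_z^\top\mid X]$ is a Stein kernel. Apply Lemma 3 and Jensen's inequality, and use $\operatorname{Var}\xi_z=1$. ∎

### 2.3 Clique recovery preliminaries

Both of our lower bounds produce a graph that could have arisen from many different planted cliques.

**Definition 1** (Ambiguity). A model is *$M$-ambiguous* if there is a random graph $G$ with random sets $T_1,\dots,T_M$ satisfying the following.

1. The sets $T_i$ that have size $k$ are pairwise distinct.
2. Uniformly in $i$, the law of $(G,T_i)$ is within total variation distance $o(1)$ of the law of $(G,S)$ under some adversary.

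Under Model 2, it suffices for Item 2 that $T_i$ and its cut have nearly the right joint law. The adversary then draws the rest of $G$ from its conditional law.

**Lemma 4.** *In an $M$-ambiguous model there is an adversary against which every estimator solves Problem 1 with probability at most $\frac n{Mk}+o(1)$, and every list of size $\lambda$ contains $S$ with probability at most $\frac\lambda M+o(1)$.*

*Proof.* Mix the $M$ adversaries uniformly. Up to error $o(1)$, we may take $S=T_i$ for a uniform $i$ independent of $(G,T_1,\dots,T_M)$. A list of size $\lambda$ contains at most $\lambda$ of the $k$-sets $T_i$. In Problem 1, each pair $(i,v)$ with $|T_i|=k$ and $v\in T_i$ has probability $\frac1{Mk}$. For each of the $n$ vertices $v$, the answer is correct for at most one $i$. ∎

For efficiency we rely on the following result.

**Proposition 1** (Theorem 1, [GW25]). *There is a constant $C_0$ such that, under Model 2 with $k\ge C_0\sqrt{n\log n}$, a polynomial-time algorithm outputs a list containing $S$ with probability at least $0.99$.*

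## 3 Oblivious Clique Recovery

An oblivious adversary must commit to its rival cliques in advance. We show that few of them are plausible, so a union bound excludes them all. Call a nonempty clique $K$ *$\theta$-isolated* if every other vertex of the graph has at most $\theta|K|$ neighbors in $K$.

**Lemma 5.** *A graph on at most $n$ vertices has at most $n^{\lceil7\log n\rceil}$ cliques that are $0.9$-isolated.*

*Proof.* Sample $h=\lceil7\log n\rceil$ vertices of such a clique $K$ with replacement. The expected number of outside vertices adjacent to all of them is at most $n\cdot0.9^h<1$. So $K$ is the common closed neighborhood of some $h$-tuple. ∎

**Theorem 4** (Oblivious clique recovery). *Under Model 1, let $k\ge10\log^2n$. List the $0.6$-isolated $k$-cliques that are disjoint from all other such cliques. With high probability, this list of pairwise disjoint sets contains $S$.*

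*Proof.* Let $b:=\lceil3\log n\rceil$. With high probability $S$ is $0.6$-isolated, by Hoeffding's inequality. The cut also contains no $b\times b$ biclique with high probability, since $n^{2b}2^{-b^2}=o(1)$.

Suppose that these events hold and that another $0.6$-isolated $k$-clique $T$ meets $S$. Any vertex of $T\setminus S$ is adjacent to all of $T\cap S$, so $|T\cap S|\le0.6k$. Then $|T\setminus S|\ge b$, which forces $|T\cap S|<b$.

Hence $K:=T\setminus S$ has size at least $0.9k$ and is $0.9$-isolated in the adversary's graph. Moreover, some vertex of $S$ is adjacent to all of $K$. The adversary's graph is independent of the cut, so by Lemma 5 such a $K$ exists with probability at most $k\,n^{\lceil7\log n\rceil}2^{-0.9k}=o(1)$. ∎

## 4 Adaptive Clique Recovery

Section 4.1 proves the upper bound. Sections 4.2 and 4.3 develop two general tools, and Section 4.4 combines them into the matching lower bound.

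### 4.1 Upper bound

Let $\ell^\star:=\lceil\log(n/k)\rceil+5$. For $k=\Theta(\sqrt{n\log n})$, this is $(\frac12+o(1))\log n$.

**Lemma 6.** *Under Model 3 with $k=\Theta(\sqrt{n\log n})$, with high probability every $k$-clique $T\ne S$ has $|T\cap S|<\ell^\star$.*

*Proof.* A fixed $\ell^\star$-subset of $S$ has at most $k/32$ common neighbors outside $S$ in expectation. By the Chernoff bound and a union bound, with high probability every such subset has at most $k/4$ of them. Similarly, every outside vertex has at most $0.6k$ neighbors in $S$. Deletions preserve both properties.

If $|T\cap S|\ge\ell^\star$, the first property gives $|T\cap S|\ge3k/4$. The second then gives $T=S$. ∎

**Theorem 5** (Upper bound). *Let $k=(C+o(1))\sqrt{n\log n}$ with $C>1/\sqrt2$, and let $s:=s(C)$. Under Model 3, and hence under Model 2, Problem 2 can be solved with high probability by a list of size at most $(1/s+o(1))\,n/k$. Problem 1 can be solved with probability at least $s-o(1)$.*

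*Proof.* Start from any family of $k$-cliques that contains $S$, such as the family of all $k$-cliques. Discard every member that shares at least $\ell^\star$ vertices with another member. By Lemma 6, $S$ survives with high probability.

Suppose that $\lambda$ cliques survive and that vertex $v$ lies in $d_v$ of them. Then $\sum_vd_v=\lambda k$ and $\sum_vd_v(d_v-1)\le\lambda^2\ell^\star$. All integers $d$ and $t$ satisfy
$$(d-t)(d-t-1)\ge0.\tag{2}$$
Summing (2) over $v$ gives $2t\lambda k-t(t+1)n\le\lambda^2\ell^\star$. Put $\sigma:=n/(\lambda k)$. Then either $\sigma>1$, or
$$\varphi(\sigma)\le\frac{n\ell^\star}{k^2}=\varphi(s)+o(1).$$
In both cases $\sigma\ge s-o(1)$, which bounds the size of the list.

For Problem 1, output a uniformly random surviving clique that contains $v$. Let $t:=\lfloor1/s\rfloor$. The average of $d_v$ over $v\in S$ is at most
$$1+\frac{\lambda\ell^\star}k\le1+\frac{\varphi(s)}s+o(1)=2t+1-t(t+1)s+o(1).$$
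By (2), we have $\frac1{d_v}\ge\frac{2t+1-d_v}{t(t+1)}$. Averaging over $v\in S$ gives success probability at least $s-o(1)$. ∎

**Corollary 3.** *Under Model 2, for each fixed $\eta>0$, the guarantees of Theorem 5 can be met in polynomial time with additional failure probability at most $\eta$.*

*Proof.* It suffices to compute a family of $k$-cliques containing $S$. Fix $J$ with $0.01^J\le\eta$ and a large constant $a$. Partition $[n]$ at random into $J$ parts.

For each $a$-set $\alpha$ and each part, take the graph induced on the common neighbors of $\alpha$ in that part. Relabel it at random, and run Proposition 1 on it with every possible clique size. Whenever the common closed neighborhood in $G$ of a returned set is a $k$-clique, add that clique to the family.

Fix $\alpha\subseteq S$, and condition on $S$, the partition, and the edges at $\alpha$. With high probability, each of the $J$ graphs has at most $2^{1-a}n$ vertices, at least $k/(2J)$ of which lie in $S$. Proposition 1 therefore applies if $a$ is large enough.

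The $J$ cuts are independent and uniform. For each cut, consider the failure probability maximized over the adversary's completions. These $J$ quantities are independent, and each has mean at most $0.01$. So all runs fail with probability at most $\eta$.

A successful run returns the intersection of $S\setminus\alpha$ with a part. With high probability, the common closed neighborhood of each such intersection is $S$. ∎

### 4.2 Absorbing biased columns

Suppose that some columns of a cut have fixed nonuniform laws. We add noise columns so that, after shuffling, all columns look independent and uniform. The noise law is random, because it must restore the fluctuations of a uniform sample as well as its mean.

**Lemma 7** (Absorption). *Let $\mu$ be a probability measure on a finite set, let $f_1,\dots,f_m$ be densities bounded by $F$, and let $w\ge1$ be an integer. Let $\xi_1,\dots,\xi_m\sim\mathrm{Exp}(1)$ and $\Gamma\sim\mathrm{Gamma}(w+1,1)$ be independent, and put*
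$$g:=-\frac1\Gamma\sum_{z=1}^m\xi_z(f_z-1).$$
*There is a density $\psi$, determined by $(\xi,\Gamma)$, with the following properties.*

1. *For every $r\ge1$, we have $\|\psi-(1+g)\|_1\le2\|g\|_r^r$.*
2. *Given $(\xi,\Gamma)$, independently draw one sample from each $f_z$ and $w$ samples from $\psi$, and shuffle them uniformly. The unconditional law of the resulting sequence is within total variation distance $\mathbb E\min\{1,\,mF\mu(\psi=0)\}$ of $\mu^{\otimes(m+w)}$.*

*Proof.* Let $h:=\sum_z\xi_zf_z$. Define $\Lambda$ by $\int(\Lambda-h)_+\,d\mu=\Gamma$, and set $\psi:=(\Lambda-h)_+/\Gamma$.

For Item 1, put $\Lambda_0:=\Gamma+\sum_z\xi_z$, so that $1+g=(\Lambda_0-h)/\Gamma$. Since $\int(\Lambda_0-h)_+\,d\mu\ge\Gamma$, we have $\Lambda\le\Lambda_0$, and so $\psi\le(1+g)_+$. Both $\psi$ and $1+g$ have integral $1$. Hence
$$\|\psi-(1+g)\|_1\le2\int(1+g)_-\,d\mu\le2\|g\|_r^r.$$

For Item 2, realize the $\xi_z$ and the samples $x_z\sim f_z$ as in Lemma 2. Order the points above the graph of $h$ by height, and let $\Lambda$ be the height of the $(w+1)$-st. The area $\int(\Lambda-h)_+\,d\mu$ has law $\mathrm{Gamma}(w+1,1)$ and is independent of $(\xi,x)$, so we may take it to be $\Gamma$. Given all these variables, the locations of the first $w$ points, in random order, are independent with density $\psi$.

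Suppose that $\psi(x_z)>0$ for every $z$. The point selected at step $z$ then has height at most $h(x_z)<\Lambda$. So our $m+w$ points are exactly the $m+w$ lowest points of the whole process. The locations of the lowest $m+w$ points are independent with law $\mu$. Finally, given $(\xi,\Gamma)$, the probability that $\psi(x_z)=0$ for some $z$ is at most $mF\mu(\psi=0)$. ∎

### 4.3 Gluing noise laws

A noise vertex has a single neighborhood, which must have a prescribed law on each of many overlapping cliques.

**Definition 2** (Consistent family). Let $\mathcal T$ be a family of subsets of $U$. Mean-zero functions $g_T:\{0,1\}^T\to\mathbb R$, for $T\in\mathcal T$, are *consistent* if $\mathbb E[g_T\mid x_{T\cap T'}]=\mathbb E[g_{T'}\mid x_{T\cap T'}]$ for all $T,T'\in\mathcal T$.

**Lemma 8** (Gluing). *Fix an integer $\tau\ge1$ and $r\ge2$. There is $\delta_0>0$ for which the following holds. Suppose that $\mathcal T$ is colored with $\tau$ colors so that sets of the same color are disjoint. Let $(g_T)$ be consistent, with $\|g_T\|_r\le\delta\le\delta_0$ and $|U|\delta^r\le\delta_0$. Then some density $\nu$ on $\{0,1\}^U$ satisfies*
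$$\big\|\mathbb E[\nu\mid x_T]-(1+g_T)\big\|_1=O(|U|\delta^r)\quad\text{for all }T\in\mathcal T.$$

*Proof.* Let $\mathcal H$ be the finite-dimensional space of consistent families, with norm $\|h\|:=\max_T\|h_T\|_r$. For $B$ contained in some $T\in\mathcal T$, put $h_B:=\mathbb E[h_T\mid x_B]$. This does not depend on the choice of $T$, and $h_\emptyset=0$.

For a nonempty set $I$ of colors, let $\mathcal B_I$ consist of the nonempty intersections formed by taking one set of each color in $I$. The members of $\mathcal B_I$ are disjoint. With $L:=2^\tau-1$ and $\lambda_I:=(-1)^{|I|+1}L$, define
$$F_h:=\frac1L\sum_{I\ne\emptyset}\ \prod_{B\in\mathcal B_I}(1+\lambda_Ih_B),\qquad\Phi(h)_T:=\mathbb E[F_h\mid x_T]-1.$$
The factors in each product are independent, so $\mathbb EF_h=1$. Thus $\Phi$ maps $\mathcal H$ continuously to itself, and
$$\Phi(h)_T=\frac1L\sum_{I\ne\emptyset}\Big(\prod_{B\in\mathcal B_I}(1+\lambda_Ih_{B\cap T})-1\Big).\tag{3}$$

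**The linear part of $\Phi$.** The linear part of (3) is $\sum_I(-1)^{|I|+1}\sum_{B\in\mathcal B_I}h_{B\cap T}$. Let $c$ be the color of $T$. If $I$ is nonempty and $c\notin I$, then $I$ and $I\cup\{c\}$ produce the same nonempty sets $B\cap T$, with opposite signs. Only $I=\{c\}$ remains, and it contributes $h_T$.

**The remainder.** Fix $I$ and $T$. Consider the operator
$$f\mapsto\big(\mathbb E[f\mid x_{B\cap T}]-\mathbb Ef\big)_{B\in\mathcal B_I}.$$
Its components are projections onto mutually orthogonal subspaces, so it has norm at most $1$ from $L^2$ to $\ell^2(L^2)$. It has norm at most $2$ from $L^\infty$ to $\ell^\infty(L^\infty)$. By the Riesz–Thorin theorem, it has norm at most $2$ from $L^r$ to $\ell^r(L^r)$.

The independent variables $\lambda_Ih_{B\cap T}$ therefore satisfy the hypotheses of Corollary 1 with $\beta=2L\|h\|$. For small $\|h\|$, Item 2 of that corollary gives
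$$\|\Phi(h)-h\|=O(\|h\|^2).$$

**Inverting $\Phi$.** For small $\delta_0$, the map $h\mapsto g+h-\Phi(h)$ sends the closed ball of radius $2\delta$ in $\mathcal H$ to itself. Brouwer's theorem gives $h$ with $\|h\|\le2\delta$ and $\Phi(h)=g$. So $F_h$ has exactly the required marginals.

**Positivity.** Each factor in $F_h$ satisfies
$$\mathbb E|1+\lambda_Ih_B|=1+2\,\mathbb E(1+\lambda_Ih_B)_-\le1+2(2L\delta)^r.$$
Each product has at most $|U|$ factors, so $\|F_h\|_1=1+O(|U|\delta^r)$. The density $\nu:=|F_h|/\|F_h\|_1$ has $\|\nu-F_h\|_1\le2(\|F_h\|_1-1)$. The claim follows because conditional expectation contracts $L^1$. ∎

### 4.4 Lower bound

We arrange the cliques according to a combinatorial design.

**Definition 3** (Design). A *$(t,\tau,Q)$-design* consists of a set of points and $M$ lines. Every line has $Q$ points, every point lies on exactly $t$ lines, and two lines share at most one point. The lines are colored with $\tau$ colors so that lines of the same color are disjoint.

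**Proposition 2.** *Fix $t,\tau\ge2$ and $\varepsilon,\gamma\in(0,\frac12)$, and let $\sqrt n\le k=O(\sqrt{n\log n})$. Suppose that there are a $(t,\tau,Q)$-design with $M$ lines and an integer $\ell\ge1$ such that*
$$Q\ell\le k,\qquad m:=Mk-\Big(1-\frac1t\Big)MQ\ell\le(1-\gamma)n.\tag{4}$$
*Suppose also that $\ell\le(\frac12-\varepsilon)\log n$ if $t=2$, and that $t\ell\le(\frac12-\varepsilon)\log n$ if $t\ge3$. Then Model 2 is $M$-ambiguous.*

We describe the construction and prove two estimates before proving the proposition.

**The cliques.** Replace every point $e$ by a block of $\ell$ vertices. Let $T_i$ consist of the blocks on line $i$ and $k-Q\ell$ private vertices. The set $U:=\bigcup_iT_i$ has size $m$. Make each $T_i$ a clique, and decide all other pairs within $U$ by independent fair coins. The remaining $w:=n-m\ge\gamma n$ vertices are the noise vertices.

**The columns on one clique.** Fix $i$. For $z\in U\setminus T_i$, let $A_z$ be the set of points on line $i$ whose block lies in a common clique $T_j$ with $z$. These sets have three properties.

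- **(D1)** We have $|A_z|\le t$. Indeed, $z$ lies in at most $t$ cliques, and each of their lines meets line $i$ at most once.
- **(D2)** Each point of line $i$ lies in exactly $N:=(t-1)(k-\ell)$ of the sets $A_z$.
- **(D3)** Two distinct points of line $i$ lie together in at most $t^2\ell$ of the sets $A_z$. Indeed, such a $z$ lies in two distinct cliques, one through each point.

Put $D:=2^\ell$ and $Y_e(x):=D\cdot\mathbf 1\{x=1\text{ on the block of }e\}-1$. The $Y_e$ are independent, with $\mathbb EY_e=0$, $\mathbb EY_e^2\le D$ and $|Y_e|\le D$. The columns of the vertices $z\in U\setminus T_i$ on $T_i$ are independent, with densities
$$f_z=\prod_{e\in A_z}(1+Y_e)\le D^t\le n.$$

Let $\Gamma\sim\mathrm{Gamma}(w+1,1)$, and let $\xi^i=(\xi_z^i)_{z\in U\setminus T_i}$ have independent $\mathrm{Exp}(1)$ entries. Lemma 7 asks for noise with density about $1+g_i$ on $T_i$, where
$$g_i=-\frac1\Gamma\Big(\sum_{e\in\text{line }i}\Theta^i_eY_e+\sum_z\xi^i_z\sum_{\substack{A\subseteq A_z\\|A|\ge2}}\prod_{e\in A}Y_e\Big),\qquad\Theta^i_e:=\sum_{z:\,e\in A_z}\xi^i_z.\tag{5}$$
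These requests are not consistent, because $\Theta^i_e$ depends on $i$. We couple them so that they nearly agree. Let $(Z_e)$ be independent standard Gaussians indexed by all the points, and put $\Theta_e:=N+\sqrt NZ_e$.

**Lemma 9.** *The vectors $\xi^1,\dots,\xi^M$ can be coupled with $(Z_e)$, independently of $\Gamma$, so that for every $i$,*
$$\mathbb E\sum_{e\in\text{line }i}(\Theta^i_e-\Theta_e)^2=O(k).$$

*Proof.* Fix $i$, and let $v_z\in\mathbb R^Q$ be the indicator vector of $A_z$ divided by $\sqrt N$. By (D2), the vector with entries $(\Theta^i_e-N)/\sqrt N$ equals $\sum_z(\xi_z^i-1)v_z$, and $\sum_zv_zv_z^\top$ has unit diagonal.

By (D1) and (D3), the bound in Corollary 2 is at most
$$Q^2\Big(\frac{t^2\ell}N\Big)^2+\frac{nt^2}{N^2}=O(1),$$
using $Q\ell\le k$, $N\ge k/2$ and $k\ge\sqrt n$. This couples $\xi^i$ with the $Z_e$ on line $i$. Now draw $(Z_e)$ first, and then draw each $\xi^i$ from its conditional law in this coupling. Rescaling by $N=O(k)$ gives the claim. ∎

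Define $\widetilde g_i$ as in (5), with $\Theta_e$ in place of $\Theta^i_e$. The family $(\widetilde g_i)$ is consistent. Two cliques that meet do so in the block of a single point $e$, and there both conditional expectations equal $-\Theta_eY_e/\Gamma$.

Let $\mathcal E$ be the event that $\Gamma\ge w/2$, all $\xi^i_z\le\log^2n$, and all $|Z_e|\le\log n$. It holds with high probability. Fix $r:=\lceil20/\varepsilon\rceil$.

**Lemma 10.** *On $\mathcal E$, for large $n$, every $i$ has $\|g_i\|_r\le n^{-\varepsilon/4}$ and $\|\widetilde g_i\|_r\le n^{-\varepsilon/4}$.*

*Proof.* Either function has the form $\sum_{1\le|A|\le t}c_A\prod_{e\in A}Y_e$. By (D2), $|c_A|=\widetilde O(n^{-1/2})$ when $|A|=1$. By (D3), $|c_A|=\widetilde O(n^{-1})$ when $|A|\ge2$. By (D1), only $O(n)$ coefficients are nonzero.

Put $X_e:=Y_e/\sqrt n$. We have $D/\sqrt n\le n^{-\varepsilon}$ and $QD/n=\widetilde O(n^{-\varepsilon})$. Summing over line $i$,
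$$\sum_e\mathbb EX_e^2\le\frac{QD}n,\qquad\sum_e\mathbb E|X_e|^r\le\frac{QD}n\Big(\frac D{\sqrt n}\Big)^{r-2}.$$
So Corollary 1 applies with $\beta=n^{-\varepsilon/3}$.

As polynomials in the $X_e$, the parts of degrees one and two have coefficients $\widetilde O(1)$. Item 1 bounds the norm of the degree-one part by $\widetilde O(\beta)$. The degree-two part is $\sum_{e'}\big(\sum_{e<e'}nc_{\{e,e'\}}X_e\big)X_{e'}$, so two applications of Item 1 bound its norm by $\widetilde O(\beta^2)$.

Higher degrees occur only when $t\ge3$. In that case Item 3, applied to the $Y_e$, bounds their norms by $\widetilde O(D^t/\sqrt n)=\widetilde O(n^{-\varepsilon})$. ∎

*Proof of Proposition 2.* Call $\Gamma$, $(Z_e)$ and $(\xi^i)_i$ the *parameters*. They are drawn independently of the edges within $U$.

On $\mathcal E$, apply Lemma 8 to $(\widetilde g_i)$ with $\delta=n^{-\varepsilon/4}$, so that $\delta^r\le n^{-5}$. This gives a density $\nu$ on $\{0,1\}^U$. To make the choice measurable, take the density of least $L^2$ norm that satisfies the conclusion of the lemma. Outside $\mathcal E$, let $\nu:=1$.

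Given the parameters, draw the neighborhoods in $U$ of the noise vertices independently from $\nu$. Place no edges between noise vertices. Finally, relabel all $n$ vertices by a uniform permutation.

Fix $i$. After relabeling, $T_i$ is a uniform $k$-set, and the columns of its cut appear in a uniformly shuffled order, independently of its position. Permuting rows preserves the uniform law. So it suffices to show that the shuffled columns are within distance $o(1)$ of independent uniform columns.

**The ideal noise law.** Let $\psi$ be the density that Lemma 7 assigns to $(f_z)$ and $(\xi^i,\Gamma)$, and let $\nu_i:=\mathbb E[\nu\mid x_{T_i}]$. On $\mathcal E$, Lemmas 7, 8 and 10 and Markov's inequality give
$$\|\psi-(1+g_i)\|_1=O(n^{-5}),\qquad\|\nu_i-(1+\widetilde g_i)\|_1=O(n^{-4}),\qquad\mu\big(1+g_i<\tfrac12\big)=O(n^{-5}).\tag{6}$$
The first and third bounds imply $\mu(\psi=0)=O(n^{-5})$. If the noise columns were drawn from $\psi$, then by Lemma 7 the shuffled columns would be within distance $\mathbb P(\mathcal E^c)+O(n^{-3})=o(1)$ of uniform.

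**Comparison with the actual law.** Let $\Delta:=\widetilde g_i-g_i$. Nonnegative numbers satisfy $(\sqrt a-\sqrt b)^2\le\min\{|a-b|,(a-b)^2/b\}$. Hence
$$\Big(\sqrt{(1+\widetilde g_i)_+}-\sqrt{(1+g_i)_+}\Big)^2$$
is at most $2\Delta^2$ where $1+g_i\ge\frac12$, and at most $|\Delta|\le\Delta^2+1$ elsewhere. Combining this with (6) and the triangle inequality, we obtain on $\mathcal E$
$$\big\|\sqrt{\nu_i}-\sqrt\psi\big\|_2^2=O\big(\|\Delta\|_2^2+n^{-4}\big).$$
The $Y_e$ are orthogonal, so $\|\Delta\|_2^2\le D\,\Gamma^{-2}\sum_e(\Theta_e^i-\Theta_e)^2$. Lemma 9 gives $\mathbb E[\mathbf 1_{\mathcal E}\|\Delta\|_2^2]=O(Dk/n^2)$.

By subadditivity of squared Hellinger distance, the total variation distance between $\nu_i^{\otimes w}$ and $\psi^{\otimes w}$ is at most $\sqrt w\,\|\sqrt{\nu_i}-\sqrt\psi\|_2$. Its average over the parameters is therefore at most
$$\mathbb P(\mathcal E^c)+O\Big(\sqrt{Dk/n+n^{-3}}\Big)=o(1).$$

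All bounds are uniform in $i$. The sets $T_i$ are distinct because any two share at most $\ell<k$ vertices. ∎

It remains to choose the designs.

**Theorem 6** (Lower bound for adaptive clique recovery). *Fix $C>0$. Model 2 is $M$-ambiguous for some $M\ge\frac n{\sigma k}$ in each of the following cases.*

1. *$C\ge1$, $k=(C+o(1))\sqrt{n\log n}$, and $\sigma\in(s(C),1)$ is fixed.*
2. *$\sqrt n\le k\le(C+o(1))\sqrt{n\log n}$ and $\sigma=20C^2\le1$.*

*In either case, some adversary limits the success probability in Problem 1 to $\sigma+o(1)$, and limits that of a list of size $\lambda$ to $\sigma\lambda k/n+o(1)$.*

*Proof.* The last claim follows from Lemma 4.

**Case 1.** Let $M$ be the least multiple of $\tau$ that is at least $n/(\sigma k)$. Split $M$ lines evenly among $\tau$ colors, and create one point for each pair of lines with different colors. This is a design with $t=2$ and $Q=(1-1/\tau)M$.

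Take $\ell:=\lfloor(\frac12-\varepsilon)\log n\rfloor$, and put $\theta:=(1-1/\tau)(1-2\varepsilon)$. Then
$$\frac{Q\ell}k\to\frac\theta{2\sigma C^2},\qquad\frac mn\to\frac1\sigma-\frac\theta{4\sigma^2C^2}.$$
The first limit is below $1$, since $\sigma>\frac12$ and $C\ge1$. Write $s=s(C)$, so that $s(1-s)=1/(4C^2)$. The second limit is below $1$ exactly when $\sigma(1-\sigma)<\theta s(1-s)$. Since $\sigma>s\ge\frac12$, this holds for large $\tau$ and small $\varepsilon$. So (4) holds for some $\gamma>0$, and Proposition 2 applies.

**Case 2.** Let $t:=\lfloor1/(5C^2)\rfloor$, so that $t\ge4$ and $t\ge4/(25C^2)$. Let $\ell:=\lceil2k^2/n\rceil\le3k^2/n$. Then $t\ell\le(0.4+o(1))\log n$.

Let $Q$ be the largest prime at most $k/\ell$. By the prime number theorem, $Q\ell=(1-o(1))k$. The lines of $\mathbb F_Q^2$ in $t$ directions form a $(t,t,Q)$-design with $M=tQ$. We have
$$m=(1+o(1))\frac{k^2}\ell\le\Big(\frac12+o(1)\Big)n,\qquad M\ge(1-o(1))\frac{tn}{3k}\ge\frac n{20C^2k}.$$
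Proposition 2 applies again. ∎

**Corollary 4.** *Under Model 2, let $k\to\infty$. The optimal success probability in Problem 1 is at most $\frac12+o(1)$ if $k\le\sqrt{n\log n}$, and it is $o(1)$ if $k=o(\sqrt{n\log n})$. If $\sqrt n\le k=o(\sqrt{n\log n})$, lists of size $O(n/k)$ have worst-case success probability $o(1)$.*

*Proof.* For fixed $k$, the optimal success probability in Problem 1 does not increase with $n$. Indeed, an instance on $n'\le n$ vertices becomes an instance on $n$ vertices if we add vertices with independent fair edges and relabel.

For the first claim, choose $n'\le n$ with $k=(1+o(1))\sqrt{n'\log n'}$ and apply Case 1 of Theorem 6. For the second, take $n':=\min\{n,k^2\}$ and apply Case 2 with arbitrarily small $C$. The third follows directly from Case 2. ∎

## 5 Clique Recovery with Deletions

Under Model 3, the cut of a clique need only be *contained* in a uniform cut. Noise vertices are then unnecessary, and a random design matches Theorem 5 for every $C$.

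### 5.1 Dominating a union of blocks

**Lemma 11.** *Let $B_1,\dots,B_M\subseteq S$ have size at most $\ell$, where $\ell\ge2$, and let each element lie in at most $t$ of them. Let $\Sigma$ contain each $j\in[M]$ independently with probability $\rho>0$. If $3t\rho\ell2^\ell\le1$, then $\bigcup_{j\in\Sigma}B_j$ can be coupled to lie inside a uniformly random subset of $S$.*

*Proof.* Let $p:=\frac12(1-\frac1\ell)$. Let $\Xi$ contain each element of $S$ with probability $p$, independently of everything else, and put $Y:=\Xi\cup\bigcup_{j\in\Sigma}B_j$.

Fix $u\in S$ and an event $\mathcal D$ that specifies $Y\setminus\{u\}$. Suppose that $u\in B_j$. Conditioning on $j\in\Sigma$ and conditioning on $B_j\setminus\{u\}\subseteq\Xi$ give the same law to $Y\setminus\{u\}$. Hence $\mathbb P(\mathcal D)\ge p^{\ell-1}\mathbb P(\mathcal D\mid j\in\Sigma)$, and Bayes' rule gives
$$\mathbb P(j\in\Sigma\mid\mathcal D)\le\rho p^{-(\ell-1)}\le3\rho2^{\ell-1}.$$
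The event $u\in\Xi$ is independent of $\mathcal D$. Therefore $\mathbb P(u\in Y\mid\mathcal D)\le p+3t\rho2^{\ell-1}\le\frac12$. Revealing $Y$ one element at a time gives the coupling. ∎

### 5.2 Lower bound with deletions

**Theorem 7.** *Let $k=(C+o(1))\sqrt{n\log n}$ with $C>0$, and fix $\sigma\in(s(C),1)$. Then Model 3 is $M$-ambiguous for $M=\lceil n/(\sigma k)\rceil$. In particular, the optimal success probability in Problem 1 is at most $s(C)+o(1)$.*

*Proof.* Since $C^2\varphi(\sigma)<\frac12$, we can fix $\sigma'\in(0,\sigma)$ and $\varepsilon>0$ with
$$(\sigma/\sigma')^2\,C^2\varphi(\sigma')<\tfrac12-2\varepsilon.$$
Put $t:=\lfloor1/\sigma'\rfloor$ and $\ell:=\lfloor(\frac12-\varepsilon)\log n\rfloor$.

**The cliques.** Each vertex $v$ independently draws $d_v\in\{t,t+1\}$ with mean $1/\sigma'$. It then *applies* to a uniformly random set $J_v\subseteq[M]$ of size $d_v$. To form $T_i$, scan the vertices in order, and admit $v$ if three conditions hold:

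1. $i\in J_v$;
2. fewer than $k$ vertices have been admitted to $T_i$;
3. for every $j\in J_v\setminus\{i\}$, fewer than $\ell$ of the vertices admitted to $T_i$ applied to $j$.

Let $G$ be the union of the cliques on the $T_i$, relabeled at random. Any two of these sets share at most $\ell$ vertices, so those of size $k$ are distinct.

**Each clique fills up.** Fix $i$. It has $(\sigma/\sigma'+o(1))k$ applicants with high probability. Equality holds in (2) for $d=d_v$, so $\mathbb E[d_v(d_v-1)]=\varphi(\sigma')/\sigma'^2$. The number of vertices applying to both $i$ and a given $j$ is therefore binomial with mean
$$\frac{n\,\varphi(\sigma')}{\sigma'^2M(M-1)}\le\Big(\frac12-2\varepsilon\Big)\log n.$$
By the Chernoff bound, this number reaches $\ell$ with probability $o(1)$. So each applicant fails the third condition with probability $o(1)$. By Markov's inequality, with high probability only $o(k)$ applicants fail it. Hence $|T_i|=k$ with high probability.

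**Each cut is dominated.** Condition on $T_i=S$ and on $(J_u)_{u\in S}$. These determine the state of the scan at every step. So the sets $J_z$ for $z\notin S$ remain independent, each conditioned on $z$ not being admitted. That event contains $\{i\notin J_z\}$ and has probability at least $\frac12$.

Put $B_j:=\{u\in S:j\in J_u\}$ for $j\ne i$, and $B_i:=\emptyset$. These blocks have size at most $\ell$, and each $u\in S$ lies in at most $t$ of them. The neighbors of $z$ in $S$ all lie in $\bigcup_{j\in J_z}B_j$.

By rejection sampling, $J_z$ is one of $\lceil2\log n\rceil$ independent unconditioned application sets, except with probability at most $n^{-2}$. The union of those sets has a permutation-invariant law and size $O(\log n)$. Let $\Sigma$ be as in Lemma 11, with $\rho:=(\log^2n)/M$. Realize this union and $\Sigma$ as initial segments of one random ordering of $[M]$. Then $J_z\subseteq\Sigma$ except with probability $O(n^{-2})$.

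Since $\rho\ell2^\ell=\widetilde O(n^{-\varepsilon})$, Lemma 11 applies. Perform this coupling independently for all $z\notin S$. It yields a uniform cut, independent of $S$, that contains the cut of $T_i$ in $G$ with high probability.

The adversary draws $G$ from its conditional law given $S$ and this uniform cut. On the exceptional event, it drops any cut edges that are not available. This proves ambiguity, and Lemma 4 gives the last claim. ∎
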